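\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ww}{\mathsf w}
\newcommand{\ba}{\mathbf a}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}

\title[Singularities without Shocks]{Singularity Formation without Shocks\\ for the Three-Dimensional Compressible Euler Equations}
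\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct arbitrarily small, smooth, compactly supported perturbations of a gas at rest that become singular without forming a shock and without imploding. For data of size $\eps$, the vorticity at one point tends to infinity at a time comparable to $1/\eps$, the shortest time that energy estimates allow. Up to that time the velocity, its divergence and the density gradient remain bounded in every H\"older class of order less than one. The result holds for every polytropic gas and for the Chaplygin gas. The proof uses a cascade of Craik--Criminale waves. Its corrections solve an endpoint problem for the vortical motion and an initial value problem for sound, and the two are coupled through local energy decay.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

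In 1860 Riemann showed that a smooth motion of a gas can steepen into a discontinuity~\cite{Riemann}. To our knowledge, every singularity constructed since then from smooth data away from vacuum is caused by compression: the density or its gradient becomes infinite. The purpose of this paper is to construct a singularity in which compression plays no part.

We consider the isentropic Euler equations
\begin{equation}\label{eq:euler}
 \partial_t\rho+\diver(\rho u)=0,\qquad
 \rho(\partial_tu+u\cdot\nabla u)+\nabla p(\rho)=0,\qquad
 p'(\rho)=\rho^{\gamma-1},
\end{equation}
on $\R^3$, near the state $(\rho,u)=(1,0)$. The gas is polytropic for $\gamma>1$ and isothermal for $\gamma=1$, and $\gamma=-1$ is the Chaplygin gas. If $(\rho_0-1,u_0)$ has size $\eps$ in $H^k$, $k\ge3$, the theory of symmetric hyperbolic systems gives a unique solution for a time at least $C^{-1}\eps^{-1}$; see~\cite{Majda}.

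Sideris proved that smooth solutions can break down~\cite{Sideris85}. He also showed that dispersion extends the lifespan to $\exp(C^{-1}\eps^{-1})$ for irrotational data supported in a fixed ball~\cite{Sideris91}. Christodoulou~\cite{Christodoulou}, and Christodoulou and Miao~\cite{CM}, described the shocks in which such solutions end. Luk and Speck~\cite{LS} and Buckmaster, Sh\-kol\-ler and Vicol~\cite{BSV} constructed shocks in the presence of vorticity. There the vorticity stays bounded while the density gradient blows up. A second type of singularity is the implosion of Merle, Rapha\"el, Rodnianski and Szeftel~\cite{MRRS} and of Buckmaster, Cao-Labora and G\'omez-Serrano~\cite{BCG}, in which the density itself is unbounded. The vorticity blow-up found by Chen, Cialdea, Shkoller and Vicol~\cite{CCSV} and by Chen~\cite{Chen} takes place during an implosion.

For the incompressible equations, blow-up from smooth data without a boundary has recently been established. Following the cascades of C\'ordoba and Mart\'inez-Zoroa~\cite{CMZ}, Alp\"oge and Buckmaster~\cite{AB} obtained it with a smooth force. OpenAI~\cite{OpenAI} obtained it without force on $\R^3$; see also~\cite{Zheng}. Alp\"oge, Buckmaster and Coiculescu~\cite{ABC} treated the torus, and Shao, Wei and Zhang~\cite{SWZ} treated axisymmetric flow. The low Mach number limit~\cite{KM} does not carry these singularities over to a gas, since it is valid only while the limit is smooth. At any fixed Mach number, the late stages of a cascade are over long before sound has crossed the flow.

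\begin{theorem}\label{thm:main}
Let $\gamma\in\R$. There are $\eps_0>0$ and $0<T_1<T_2$ with the following property. For every $0<\eps\le\eps_0$ there are data with $\rho_0-1,\,u_0\in C_c^\infty(\R^3)$ and
\begin{equation}\label{eq:small}
 \|\rho_0-1\|_{H^k}+\|u_0\|_{H^k}\le C_k\eps\qquad(k\ge0),
\end{equation}
whose maximal smooth solution of \eqref{eq:euler} has lifespan $T_*\in[T_1/\eps,T_2/\eps]$ and satisfies
\begin{equation}\label{eq:blow}
 \lim_{t\uparrow T_*}|\curl u(t,0)|=\infty .
\end{equation}
For every $0<\beta<1$ and every $t<T_*$,
\begin{equation}\label{eq:noshock}
 \|u(t)\|_{C^\beta}\le C_\beta\eps,\qquad
 \|\rho(t)-1\|_{C^{1,\beta}}+\|\diver u(t)\|_{C^\beta}\le C_\beta\eps^2 .
\end{equation}
Outside any neighborhood of the origin, all derivatives of $(\rho,u)$ remain bounded as $t\uparrow T_*$. The constants $C_k$ and $C_\beta$ do not depend on $\eps$.
\end{theorem}

\begin{remark}
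For each $k\ge3$, the theorem shows that the shortest lifespan among data of size $\eps$ in $H^k$ is comparable to $1/\eps$. Thus the classical lower bound is sharp.
\end{remark}

\begin{remark}
The Chaplygin gas is totally linearly degenerate. Majda~\cite{Majda} conjectured that such systems typically have global smooth solutions unless the solution itself blows up, and the Chaplygin gas is a standard test case; see Godin~\cite{Godin} for small spherically symmetric data. The case $\gamma=-1$ of the theorem shows that this cannot hold for all data, even for small data whose solution stays uniformly close to the constant state.
\end{remark}

\begin{remark}
The construction is uniform in the Mach number. As $\eps\to0$, a subsequence of the rescaled solutions of Section~\ref{sec:limit} converges, locally smoothly before the limiting blow-up time, to an incompressible solution on $\R^3$ with unbounded vorticity.
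\end{remark}

The data are tuned at every scale, and we do not claim that the singularity is stable. The radius of their support depends on $\eps$.

\subsection{Vortical waves in a gas}
Write the velocity as $\eps u(\eps t,x)$ and the enthalpy $\int_1^\rho s^{\gamma-2}\,ds$ as $\eps^2h(\eps t,x)$. From now on $u$ and $t$ denote the rescaled variables. With
\[
 D_t=\partial_t+u\cdot\nabla,\qquad c^2=\rho^{\gamma-1}=1+(\gamma-1)\eps^2h,
\]
the system \eqref{eq:euler} becomes $\cR(u,h)=0$, where
\begin{equation}\label{eq:R}
 \cR(u,h)=\bigl(D_tu+\nabla h,\ \ \eps D_th+\eps^{-1}c^2\diver u\bigr).
\end{equation}
We take $u$ odd and $h$ even in $x$, so that the origin is a fixed particle.

A wave $\lambda^{-1}\ba F(\lambda k\cdot x)$ with $\ba\cdot k=0$ does not compress the gas. Over a background with gradient $M(t)$ at the origin, its wave vector and amplitude obey, to leading order in $\lambda$, the equations of Craik and Criminale~\cite{CC}:
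\begin{equation}\label{eq:CC}
 k'=-M^Tk,\qquad \ba'=-M\ba+2\,\frac{k\cdot M\ba}{|k|^2}\,k,\qquad k\cdot\ba=0 .
\end{equation}
If $F'(0)=1$, the wave adds the shear $\ba\otimes k$ to the gradient at the origin. A strong shear with the right orientation amplifies a second wave from a tiny size to a much stronger shear, and this can be repeated. Each wave changes the enthalpy only by a term of order $\lambda^{-2}$. This is the reason for \eqref{eq:noshock}.

\subsection{Corrections in the presence of sound}
A localized wave leaves a non-oscillatory error, which must be removed by solving the linearized equations. Over a shear of strength $\sigma$, solving them forward may cost a factor $e^{C\sigma t}$, far more than the gain of the wave. In \cite{OpenAI,ABC} one asks instead that the particle displacement $\xi$ vanish at both ends of the time interval. That problem is coercive as soon as the pressure Hessian is bounded above.

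For a gas the corresponding quadratic form is
\[
 \iint\rho\,\Bigl(|D_t\xi|^2-\xi\cdot D^2h\,\xi-\frac{c^2}{\eps^2\rho^2}|\diver(\rho\xi)|^2\Bigr)\,dx\,dt .
\]
It has infinitely many negative directions on every time interval, because sound waves have conjugate points at arbitrarily short times. So neither the initial value problem nor the endpoint problem is usable by itself.

We impose the endpoint conditions on the solenoidal part of the correction and initial conditions on its potential part. The two parts are coupled by the velocity gradient, whose supremum is unbounded along the cascade. However, the strong shears lie in very small balls about the origin, and sound leaves such balls quickly. We keep the bound $|\nabla u|\le C(1+|x|^{-1/16})$ at all steps. A Morawetz estimate then makes the coupling a contraction, uniformly in the step and in $\eps$. The resulting inverse, Theorem~\ref{thm:inverse}, is the main new ingredient.

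\subsection{Provenance}
Amplification by successive Craik--Criminale waves, the endpoint problem, and the use of a one-sided profile to bound the pressure Hessian come from \cite{OpenAI,ABC}. We quote the analysis of \eqref{eq:CC} from \cite[Section~2]{ABC} as Proposition~\ref{prop:ABC}, and the profile from \cite[Lemma~3.1]{ABC}. Our arrangement of the iteration, with smoothed approximate solutions whose residual is passed to the next step, also follows \cite{ABC}. The multiplier in Lemma~\ref{lem:sound} is of the type introduced by Morawetz~\cite{Morawetz}; for perturbed metrics see Metcalfe and Sogge~\cite{MS}. Splitting a linear disturbance into vortical and potential parts is classical in aeroacoustics~\cite{Goldstein}.

Section~\ref{sec:wave} treats the amplitude equations, and Section~\ref{sec:inverse} constructs the inverse. Section~\ref{sec:step} adds one wave, Section~\ref{sec:sequence} iterates, and Section~\ref{sec:limit} passes to the limit.

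\subsection*{Conventions}
We write $(\nabla u)_{il}=\partial_lu_i$ and $\omega=\curl u$. The map $X_{s,t}$ carries particle positions at time $s$ to their positions at time $t$. The symbol $\partial^\alpha$ denotes a derivative in $(t,x)$ that contains $\alpha_0$ time derivatives. Norms are over space and time unless a time is indicated. We use the weight
\[
 \ww(x)=\min(1,|x|)^{-1/8}.
\]
No constant depends on $\eps$. Constants and exponents written $C$ depend only on $\gamma$ and on fixed choices of functions.

\subsection{Choice of parameters}\label{sec:par}
Step $j$ has a shear strength $\sigma_j$, a frequency $\lambda_j$, a logarithmic gain $L_j$ and an order of smoothness $m_j$. With $K\ge40$ a large fixed integer and $N$ a large parameter, put
\begin{equation}\label{eq:par}
\begin{gathered}
 \sigma_j=N^{20^j},\quad W_j=\sigma_j^2,\qquad
 \lambda_0=e^{(\log N)^2},\quad \lambda_j=\lambda_{j-1}^{K_j},\quad K_j=K(m_j+1),\\
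 L_j=(\log\lambda_j)^2,\qquad \zeta_j=L_{j+1}^{-2},\qquad \tau_j=\sigma_{j-1}^{-1/2}L_{j+1}^3 .
\end{gathered}
\end{equation}
The orders will satisfy $m_j\le m_{j+1}\le m_j+1$. Hence the numbers of iterations and of derivatives used at step $j$ are bounded by functions of $m_j$. We write $C_*$ for a constant that may depend on $m_j$, but not otherwise on $j$ or $N$.

Let $\mathcal B(m)\ge K(m+1)$ be a nondecreasing function that dominates the finitely many constants $C_*$ occurring below at order $m$. For large $N$ we can choose $m_j\to\infty$ so slowly that $m_1=10$ and $\mathcal B(m_j)\le(\log N+j)^{1/2}$. Now $\log W_j=2\cdot20^j\log N$, while $\log\lambda_{j-1}\ge40^{j-1}(\log N)^2$ and $\log L_{j+1}\le Cj\log(\log N+j)$. Therefore, for any fixed exponent $C$ and large $N$,
\begin{equation}\label{eq:scales}
 W_j^{C_*}\le\lambda_{j-1},\qquad L_{j+1}^C\le\sigma_{j-1},\qquad
 C_*\log\lambda_j\le L_j,\qquad \tau_{j+1}\le\tau_j/4\qquad(j\ge1).
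\end{equation}
Thus the gains are negligible compared with the strengths, and the strengths are negligible compared with the frequencies. Finally we take $\eps_0=\lambda_1^{-11}$.

\section{Amplification of a wave}\label{sec:wave}

A \emph{wave over $M$} is a solution of \eqref{eq:CC} with $k\ne0$ and $\ba\ne0$. Its \emph{frame} is $E_1=k/|k|$, $E_2=\ba/|\ba|$, $E_3=E_1\times E_2$. Its \emph{strength} is $|k||\ba|$, and its \emph{couplings} are
\[
 \nu=E_1\cdot ME_2,\qquad \eta=E_3\cdot ME_2 .
\]
By \eqref{eq:CC}, the derivatives of the frame and of the logarithm of the strength are at most $C|M|$.

Let $(k_p,\ba_p)$ be a wave over a smooth matrix $B(t)$ on $[t_0,S]$, with frame $(E_i)$. Let $\sigma$ and $\nu,\eta>0$ be its strength and couplings at $t_0$, and let
\begin{equation}\label{eq:split}
 M=B+\ba_p\otimes k_p+E
\end{equation}
with $E$ continuous. Put $r=\sqrt{2\sigma\nu}$, $\zeta=\eta/\nu$, $T=r(S-t_0)$ and
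\[
 \delta=\sup\Bigl|\frac{\nu(t)}\nu-1\Bigr|+\sup\Bigl|\frac{\eta(t)}\eta-1\Bigr|
 +\frac{\sup|B|}r+\frac{\sup|E|}\nu .
\]
Let $(k,\ba)$ be the wave over $M$ with $k(t_0)=E_3$ and $\ba(t_0)=E_2-(r/\sigma)E_1$, and let $\nu_+,\eta_+$ be its couplings.

\begin{proposition}[{\cite[Lemmas 2.4, 2.6, 2.7 and Proposition 2.8]{ABC}}]\label{prop:ABC}
There is an absolute constant $C_a$ such that the following holds. Suppose that $\tr B=0$ and
\[
 C_a\zeta\le1,\qquad C_aT^{C_a}\delta\le\zeta,\qquad
 0<\zeta_+\le\zeta/32,\qquad T\ge2(\zeta\zeta_+)^{-1/2}.
\]
Then, on $[t_0,S]$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $k\cdot E_3\ge1/2$ and $|k|\le CT^2$.
\item Every solution $\mathbf b\perp k$ of the amplitude equation in \eqref{eq:CC} satisfies
$|\mathbf b(t)|/|\ba(t)|\le C(\sigma/r)|\mathbf b(s)|/|\ba(s)|$ for $s\le t$.
\item $\nu_+\ge\zeta\nu/2$.
\item $|\ba(t)|\le Ce^{-\zeta^{-1/2}}\max|\ba|$ when $r(t-t_0)\le1$.
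\item There is a time $t_+$ with $2/\zeta\le r(t_+-t_0)\le2(\zeta\zeta_+)^{-1/2}$ at which
\[
 \eta_+/\nu_+=\zeta_+,\qquad |\nu_+/\nu-1|\le\zeta,\qquad |k||\ba|\ge C^{-1}\max|\ba| .
\]
\end{enumerate}
\end{proposition}

In a gas the velocity gradient is not trace free. Its trace can be removed by a change of time.

\begin{lemma}\label{lem:trace}
Suppose that $|\tr B|\le C_0$. If $C_a$ is enlarged in terms of $C_0$, if $\delta$ is replaced by $\delta+(S-t_0)$, and if $T\ge4(\zeta\zeta_+)^{-1/2}$, then Proposition~\ref{prop:ABC} remains valid, with each numerical constant in its inequalities weakened by at most a factor of two.
\end{lemma}
\begin{proof}
Put $d=\frac13\tr B$ and $\vartheta(t)=\exp(-2\int_{t_0}^td)$. Multiplying both vectors of a wave by $\vartheta^{-1/2}$ turns a wave over $B$ into a wave over $B-d\Id$, and a wave over $M$ into a wave over $M-d\Id$. Frames and couplings do not change. Equations \eqref{eq:CC} are also preserved if we divide the matrix by $\vartheta$ and use the time $\int\vartheta\,dt$. Denoting the rescaled preceding wave by $(\tilde k_p,\tilde\ba_p)$, we have
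\[
 \vartheta^{-1}(M-d\Id)=\vartheta^{-1}(B-d\Id)+\tilde\ba_p\otimes\tilde k_p+\vartheta^{-1}E .
\]
In the new time this has the form \eqref{eq:split} with a trace-free first term, and $\sigma,\nu,\eta$ are unchanged at $t_0$. Since $|\vartheta-1|\le CC_0(S-t_0)$, the new error is at most $C(1+C_0)(\delta+S-t_0)$. Apply Proposition~\ref{prop:ABC} and return to the original variables. The ratio $\eta_+/\nu_+$ is unaffected, and $|\vartheta-1|\le\zeta/4$ for large $C_a$.
\end{proof}

\section{Selecting initial data by a mixed problem}\label{sec:inverse}

\subsection{Parents}\label{sec:parent}
In this section and the next we fix the step $j$ and write
\[
 D=\lambda_{j-1}^4,\qquad W=W_{j-1},\qquad \Lambda=D^{C_1},\qquad \lambda=\lambda_j,\qquad\sigma=\sigma_j .
\]
The exponent $C_1$ is fixed below. Then $K$ is chosen so large that
\begin{equation}\label{eq:K}
 \Lambda^{C(m_j+1)}\le\lambda^{1/4}
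\end{equation}
for each of the finitely many exponents $C$ that occur. We write $A\lesssim B$ for $A\le W^{C_*}B$. By \eqref{eq:scales}, such a factor is at most $D$.

Let $C_0$ be a constant, fixed in Section~\ref{sec:sequence}. Let $I=[t_-,S]$ have length between $D^{-1}$ and $T_0$, where $T_0$ is small in terms of $C_0$. A \emph{parent} is a smooth pair $(u,h)$ on $I\times\R^3$, with $u$ odd and $h$ even, that satisfies the following conditions.
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item $|u|+|h|+|\nabla h|+\eps^{-1}|\diver u|\le C_0$, \ $|\nabla u|\le C_0\ww^{1/2}$, \ and $D^2h\le C_0\Id$.
\item $|\nabla u|+|D^2h|+|\nabla X_{s,t}|\le W$ for $s,t\in I$.
\item Every derivative $\partial^\alpha$ of $(u,\eps h,\nabla h,\eps^{-1}\diver u)$ lies in $L^2\cap L^\infty$. Its norm is at most $D^{1+|\alpha|}$ for $|\alpha|\le n_*$.
\item $\|\cR(u,h)\|_{L^2}\le\lambda^{-10}$.
\end{enumerate}
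Here $n_*$ is a function of $m_j$, more than twice as large as all orders used below. We measure derivatives on the scale $\Lambda^{-1}$:
\[
 \|f\|_{m,n}=\sum_{|\alpha|\le m,\ \alpha_0\le n}\Lambda^{-|\alpha|}\|\partial^\alpha f\|_{L^2(I\times\R^3)},
 \qquad \|f\|_m=\|f\|_{m,m}.
\]

We record some consequences. Interpolating between (P3) and (P4), and using Sobolev embedding, gives
\begin{equation}\label{eq:res}
 \|\cR\|_m\le\lambda^{-4},\qquad \Lambda^{-|\alpha|}|\partial^\alpha\cR|\le\lambda^{-3}
\end{equation}
at the orders used. Hence $\eps D_th$ is bounded by a constant, $|\partial_tu|\le CW$, and
\begin{equation}\label{eq:H}
 H:=-\nabla D_tu=D^2h-\nabla\cR_1\le(C_0+1)\Id
\end{equation}
as a quadratic form. Also $|D_t\nabla u|\le CW^2$.

Differentiate the flow equation and use variation of constants, with the propagator bounded by (P2). Induction on the order, as in \cite[Proposition~5.1]{ABC}, gives $|\partial^\alpha X_{s,t}|\le C_*D^{C|\alpha|}$ for $|\alpha|\ge1$. The coefficients of the linear problems below are built from $u$, $h$ and the flow. Their derivatives of order $|\alpha|$ are therefore at most $C_*D^{C(1+|\alpha|)}$. We take $C_1$ much larger than these exponents. Then a term in which a scaled derivative $\Lambda^{-1}\partial$ falls on a coefficient carries a factor $\Lambda^{-1/2}$. Moreover, by (P2), passing between Eulerian and Lagrangian coordinates changes the scaled norms by a factor $\lesssim1$.

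Let $\rho$ be the density determined by $h$. Let $\varrho$ be the solution of $D_t\varrho+\varrho\diver u=0$ with $\varrho(t_-)=\rho(t_-)$. Since $D_t\log(\rho/\varrho)=\eps\cR_2/c^2$, the bounds \eqref{eq:res} give
\begin{equation}\label{eq:mismatch}
 \Lambda^{-|\alpha|}\bigl|\partial^\alpha\bigl(\eps^{-1}\nabla\log(\rho/\varrho)\bigr)\bigr|\le\lambda^{-2}.
\end{equation}
In particular $|\varrho-1|+|c^2-1|\le C\eps$ and $\eps^{-1}|\nabla\varrho|\le C$.

The residual of a perturbed pair is
\begin{equation}\label{eq:expand}
\begin{split}
 \cR(u+w,h+\pi)={}&\cR(u,h)+\cL(w,\pi)+\bigl(0,\ \eps^{-1}c^2\,w\cdot\nabla\log(\rho/\varrho)\bigr)\\
 &+\bigl(w\cdot\nabla w,\ \ \eps w\cdot\nabla\pi+(\gamma-1)\eps\pi\diver w\bigr),
\end{split}
\end{equation}
where
\[
 \cL(w,\pi)=\Bigl(D_tw+w\cdot\nabla u+\nabla\pi,\ \
 \eps D_t\pi+(\gamma-1)\eps\pi\diver u+\frac{c^2}{\eps\varrho}\diver(\varrho w)\Bigr).
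\]
Our task in this section is to invert $\cL$.

\subsection{The potential part}
Write $\|f\|_{(\mu)}=\|e^{-\mu(t-t_-)}f\|_{L^2(I\times\R^3)}$.

\begin{lemma}\label{lem:sound}
There are $\mu_0$ and $C$, depending only on $C_0$ and $\gamma$, with the following property. Let $U=(v,z)$ vanish at $t_-$, have its derivatives in $L^2$, and satisfy
\begin{equation}\label{eq:sound}
 D_tv+\eps^{-1}\nabla z=f_1,\qquad D_tz+\eps^{-1}c^2\diver v=f_2,\qquad \curl v=0 .
\end{equation}
Then, with $f=(f_1,f_2)$,
\begin{equation}\label{eq:LED}
 \|\ww U\|_{(\mu)}\le C\mu^{-1/2}\|\ww^{-1}f\|_{(\mu)}\qquad(\mu\ge\mu_0).
\end{equation}
\end{lemma}
\begin{proof}
Put $\mathcal I=\|\ww U\|_{(\mu)}\bigl(\|\ww^{-1}f\|_{(\mu)}+\|U\|_{(\mu)}\bigr)$. Multiply the equations by $v$ and by $z/c^2$. The terms containing $\eps^{-1}$ form a divergence, and $\diver u$ and $D_tc^2$ are bounded. Hence
\begin{equation}\label{eq:energy}
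 \mu\|U\|_{(\mu)}^2+\sup_te^{-2\mu(t-t_-)}\|U(t)\|_{L^2}^2\le C\mathcal I .
\end{equation}

Write $v=\nabla\varphi$, with $\varphi$ decaying at infinity. Then $D_t\varphi+z/\eps=\Phi$, where $\Phi$ decays and $\nabla\Phi=f_1+(\nabla u)^Tv$. Define
\[
 \upsilon(s)=\frac{\sqrt s}{1+\sqrt s},\qquad \psi(x)=\frac{\upsilon(|x|)}{|x|},\qquad Y=\psi x,\qquad
 \mathcal M(t)=\eps\int c^{-2}z\,(Y\cdot v+\psi\varphi)\,dx .
\]
Since $\upsilon$ is bounded and concave, we have
\[
 \diver Y=\upsilon'+2\psi,\qquad \nabla Y\ge\upsilon'\Id,\qquad
 \Delta\psi=\upsilon''/|x|\le0,\qquad \ww^4\le C(1+\upsilon').
\]
Hardy's inequality gives $|\mathcal M|\le C\|U(t)\|_{L^2}^2$. We also use its weighted forms
$\|\ww^{\pm1}g/|x|\|_{L^2}\le C\|\ww^{\pm1}\nabla g\|_{L^2}$ for decaying $g$.

Differentiate $\mathcal M$ along the flow. The terms in which $\eps^{-1}$ cancels the prefactor $\eps$ are
\begin{multline*}
 -\int\diver v\,(Y\cdot v+\psi\varphi)-\int c^{-2}z\,(Y\cdot\nabla z+\psi z)\\
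 =\int\Bigl(v\cdot\nabla Y\,v-\tfrac12\upsilon'|v|^2-\tfrac12\Delta\psi\,\varphi^2
 +\tfrac12\upsilon'c^{-2}z^2+\tfrac12z^2\,Y\cdot\nabla c^{-2}\Bigr).
\end{multline*}
Here we used $\curl v=0$. The right side is at least $\int(\frac14\upsilon'-C)|U|^2$.

Since $u(t,0)=0$, (P1) gives $|u|\le C\min(1,|x|^{1/2})$. Thus $|D_tY|\le C$ and $|D_t\psi|\le C/|x|$. The remaining terms of $\mathcal M'$ are therefore bounded by
\[
 C\int\Bigl((|z|+|f_2|)\bigl(|v|+|\varphi|/|x|\bigr)+|z|\bigl(|f_1|+|\Phi|/|x|\bigr)\Bigr).
\]
By (P1), $|\ww^{-1}\nabla\Phi|\le|\ww^{-1}f_1|+C|v|$. Multiply by $e^{-2\mu(t-t_-)}$, integrate in time, and use Hardy's inequalities. The terms containing $\mathcal M$ itself are controlled by \eqref{eq:energy}. We obtain $\|\ww^2U\|_{(\mu)}^2\le C\mathcal I$, and hence
\[
 \|\ww U\|_{(\mu)}^2\le\|U\|_{(\mu)}\|\ww^2U\|_{(\mu)}\le C\mu^{-1/2}\mathcal I .
\]
Since $\|U\|_{(\mu)}\le\|\ww U\|_{(\mu)}$, this gives \eqref{eq:LED} for large $\mu$.
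\end{proof}

\subsection{The solenoidal part}
Call a field $b$ \emph{solenoidal} if $\diver(\varrho b)=0$. Let $\cQ$ be the projection onto gradients along solenoidal fields. If $\cQ_0=\nabla\Delta^{-1}\diver$, then
\[
 \cQ f=\cQ_0\bigl(\varrho f+(1-\varrho)\cQ f\bigr).
\]
The weight $\ww^{-2}$ is of class $A_2$, so $\cQ_0$ is bounded for the norm $\|\ww^{-1}\cdot\|_{L^2}$; see \cite[Chapter~V]{Stein}. Since $\varrho-1$ is small, the same holds for $\cQ$. Differentiating the last identity shows that $\cQ$ is bounded for each norm $\|\cdot\|_{m,n}$. It also shows that $\Lambda^{-|\alpha|}[\partial^\alpha,\cQ]$ involves only scaled derivatives of order less than $|\alpha|$.

\begin{lemma}\label{lem:sol}
There is a linear map $G\mapsto(b,\nabla q)$ such that
\begin{equation}\label{eq:sol}
 D_tb+b\cdot\nabla u+\nabla q=G,\qquad \diver(\varrho b)=0 .
\end{equation}
Here $\nabla q=\cQ G+\nabla q_b$ with $\nabla q_b=-2\cQ(b\cdot\nabla u)$, and
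\begin{gather}
 \|\ww^{-1}\nabla q\|_{L^2}\le C\|G\|_{L^2},\label{eq:sol0}\\
 \|b\|_{m,n}+\|\nabla q_b\|_{m,n}\lesssim\|G\|_{m,\max(n-1,0)},\qquad
 \|\nabla D_tq_b\|_{m,0}\lesssim\|G\|_{m,0}.\label{eq:solm}
\end{gather}
The constant in \eqref{eq:sol0} depends only on $C_0$ and $\gamma$.
\end{lemma}
\begin{proof}
Use the positions at time $t_-$ as labels, and let $J=\nabla X_{t_-,t}$. Write a field as $\xi=Jy/\varrho(t_-)$ in these coordinates. By the Piola identity, $\xi$ is solenoidal exactly when $y$ is divergence free in the label. The field $D_t\xi-\xi\cdot\nabla u$ corresponds to $\partial_ty$, so it is solenoidal whenever $\xi$ is.

We seek $b=D_t\xi-\xi\cdot\nabla u$, with $\xi$ solenoidal and zero at both ends of $I$. Then $D_tb+b\cdot\nabla u=D_t^2\xi+H\xi$. Thus the weak form of \eqref{eq:sol} is
\begin{equation}\label{eq:weak}
 \iint\varrho\,\bigl(D_t\xi\cdot D_t\xi'-H\xi\cdot\xi'\bigr)=-\iint\varrho\,G\cdot\xi'
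\end{equation}
for all $\xi'$ of the same class. The flow preserves $\varrho\,dx$, so Poincar\'e's inequality in time holds along the trajectories. By \eqref{eq:H} and $|I|\le T_0$, the form at $\xi'=\xi$ is at least $\frac12\iint\varrho|D_t\xi|^2$. The Lax--Milgram lemma gives a unique solution, with $\|\xi\|_{L^2}+\|D_t\xi\|_{L^2}\le C\|G\|_{L^2}$. By (P1), $\|\ww^{-1/2}b\|_{L^2}\le C\|G\|_{L^2}$.

Since $D_tb-b\cdot\nabla u$ is solenoidal, applying $\cQ$ to \eqref{eq:sol} gives the formula for $\nabla q$. Using (P1) once more gives \eqref{eq:sol0}.

In the variable $y$, the constraint and the end conditions are invariant under translations of the label. By (P2), the form controls $C^{-1}W^{-4}\|\partial_ty\|_{L^2}^2$. Apply a scaled label derivative to \eqref{eq:weak} and test with the same derivative of $y$. Every commutator has a derivative on a coefficient and fewer derivatives on $y$. Induction on the order gives $\|b\|_{m,0}\lesssim\|G\|_{m,0}$. Time derivatives follow from
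\begin{equation}\label{eq:Dtb}
 D_tb=G-b\cdot\nabla u-\cQ(G-2b\cdot\nabla u).
\end{equation}
For $n\ge1$ this gives $\|b\|_{m,n}\lesssim\|b\|_{m,n-1}+\|G\|_{m,n-1}$, which proves the first bound in \eqref{eq:solm}.

For the second, put $g=-2b\cdot\nabla u$. The field $\nabla q_b-g$ is solenoidal, and so is its image under $D_t-\nabla u$. Therefore
\[
 \nabla D_tq_b=\cQ\bigl((\nabla u+\nabla u^T)\nabla q_b+D_tg-g\cdot\nabla u\bigr).
\]
Now use \eqref{eq:Dtb} and $|D_t\nabla u|\le CW^2$.
\end{proof}

\subsection{The inverse}
Let $\chi(t)\in[0,1]$ be a smooth function that vanishes near $t_-$ and satisfies $|\chi^{(n)}|\le C_nD^n$. The size of a perturbation is measured through
\[
 \cZ(w,\pi)=\bigl(w,\ \eps\pi,\ \nabla\pi,\ \eps^{-1}\diver w\bigr).
\]

\begin{theorem}\label{thm:inverse}
There is a linear map $(f,g)\mapsto(w,\pi)$ such that $\cL(w,\pi)=(f,g)$ at the times when $\chi=1$, and
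\begin{equation}\label{eq:inverse}
 \|\cZ(w,\pi)\|_m\le\Lambda^2\|(f,g)\|_{m+1}.
\end{equation}
If $f$ is odd and $g$ is even, then $w$ is odd and $\pi$ is even.
\end{theorem}
\begin{proof}
We take $w=b+v$ and $\pi=z/\eps$. Here $(b,\nabla q)$ is given by Lemma~\ref{lem:sol} with
\begin{equation}\label{eq:G}
 G=f-\omega\times v,
\end{equation}
and $U=(v,z)$ is the solution with zero data at $t_-$ of the symmetrizable hyperbolic system
\begin{equation}\label{eq:ac}
\begin{split}
 D_tv+(\nabla u)^Tv+\eps^{-1}\nabla z&=\chi\nabla q,\\
 D_tz+(\gamma-1)z\diver u+\frac{c^2}{\eps\varrho}\diver(\varrho v)&=\chi g .
\end{split}
\end{equation}
The first equation preserves $\curl v=0$. Since $v\cdot\nabla u-(\nabla u)^Tv=\omega\times v$, adding \eqref{eq:sol} and \eqref{eq:ac} gives $\cL(w,\pi)=(f,g)$ when $\chi=1$.

\emph{Existence.} The system \eqref{eq:ac} has the form \eqref{eq:sound}, with terms of order zero whose coefficients are at most $C\ww^{1/2}$. They contribute at most $C\|U\|_{(\mu)}$ to $\|\ww^{-1}f\|_{(\mu)}$ in \eqref{eq:LED}, and are absorbed for large $\mu$. Take $\mu=1/|I|$. By \eqref{eq:LED} and \eqref{eq:sol0},
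\[
 \|\omega\times v\|_{L^2}\le C\|\ww U\|_{L^2}\le C|I|^{1/2}\bigl(\|G\|_{L^2}+\|g\|_{L^2}\bigr).
\]
For small $T_0$, equation \eqref{eq:G} is thus a contraction for $G$ in $L^2$. We obtain a unique solution with $\|U\|_0+\|G\|_0\le C\|(f,g)\|_0$. Uniqueness gives the assertion on parity.

\emph{Derivatives.} We prove that $\|U\|_{m,n}\lesssim\|(f,g)\|_m$, by induction on $m$ and, for fixed $m$, on $n$. Call a term \emph{lower} if its $L^2$ norm is $\lesssim\|(f,g)\|_m$ by the preceding cases. Let $U_\alpha=\Lambda^{-m}\partial^\alpha U$ with $|\alpha|=m\ge1$ and $\alpha_0=n$. Because of the cutoff, $U_\alpha$ vanishes at $t_-$. Differentiating \eqref{eq:ac} shows that $U_\alpha$ solves \eqref{eq:sound}. Its source consists of the following terms.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The terms of order zero, and the commutators in which exactly one spatial derivative falls on $u$ in $D_t$ or on $\eps^{-1}c^2$. By (P1), they are at most $C_*\ww^{1/2}\sum|U_{\alpha'}|$, where $\alpha'$ has the same orders $(m,n)$.
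\item The commutators in which exactly one time derivative falls on these two coefficients. They contain $n-1$ time derivatives of $U$, and their coefficients are at most $CW$. They are lower, as are all other commutators.
\item The term $-\chi\cQ(\omega\times v_\alpha)$, and the lower terms coming from $f$ and $g$.
\item The term $\chi\Lambda^{-m}\partial^\alpha\nabla q_b$ in the first equation.
\end{enumerate}
If $n\ge1$, then (iv) is lower by \eqref{eq:solm} and \eqref{eq:G}. If $n=0$, we remove it by replacing $z_\alpha$ with $z_\alpha-z'$, where $z'=\eps\chi\Lambda^{-m}\partial^\alpha q_b$. This cancels (iv) and adds $-D_tz'$ to the second equation. Since $m\ge1$, \eqref{eq:solm} gives
\[
 \|z'\|_{L^2}+\|D_tz'\|_{L^2}\lesssim\|\nabla q_b\|_{m-1,0}+\|\nabla D_tq_b\|_{m-1,0}\lesssim\|G\|_{m-1,0}.
\]
So both $z'$ and $D_tz'$ are lower.

The terms (i) and the first term of (iii) contribute at most $C_*\sum\|U_{\alpha'}\|_{(\mu)}$ to the right side of \eqref{eq:LED}. We absorb them by taking $\mu$ large in terms of $m$, which costs only a constant $C_*$. This closes the induction. Carried out with spatial difference quotients, the same argument shows that the derivatives exist; time derivatives then exist by the equations.

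By \eqref{eq:solm}, also $\|b\|_m\lesssim\|(f,g)\|_m$. Finally, \eqref{eq:ac} expresses $\nabla\pi$ and $\eps^{-1}\diver v$ through one more derivative of $U$, with no negative power of $\eps$. Moreover $\eps^{-1}\diver b=-\eps^{-1}b\cdot\nabla\log\varrho$. This proves \eqref{eq:inverse}.
\end{proof}

\section{Adding a localized wave}\label{sec:step}

\subsection{The step}
Let $(u,h)$ be a parent on $I=[t_-,S]$, and put $M(t)=\nabla u(t,0)$. Let $(k,\ba)$ be a wave over $M$ on $[t_0,S]\subset I$, with $|k(t_0)|=1$, and put $\Gamma=|\ba|/\max|\ba|$. We make three assumptions.
\begin{enumerate}[label=(W\arabic*),leftmargin=*]
\item Every solution $\mathbf b\perp k$ of the amplitude equation satisfies $|\mathbf b(t)|/\Gamma(t)\le D|\mathbf b(s)|/\Gamma(s)$ for $s\le t$.
\item $|k||\ba|\le\sigma^{5/4}$, and the first coupling is at least $D^{-1}$.
\item A smooth cutoff $\widetilde\chi(t)\in[0,1]$ is given, with $|\widetilde\chi^{(n)}|\le C_nD^n$. Either $t_0=t_-$ and $\widetilde\chi\equiv1$, or $\widetilde\chi=0$ for $t\le t_0$ and $\Gamma\le\lambda_{j+1}^{-20}$ on $\supp\widetilde\chi'$.
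\end{enumerate}
Let $I'=[t_-',S]$, where $t_-'\ge t_-+D^{-1}$.

\begin{proposition}\label{prop:step}
There is a smooth pair $(w,\pi)$ on $I'\times\R^3$, with $w$ odd and $\pi$ even, such that the following hold for $\cZ=\cZ(w,\pi)$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\|\cR(u+w,h+\pi)\|_{L^2}\le\lambda_{j+1}^{-10}$.
\item $\|\partial^\alpha\cZ\|_{L^2\cap L^\infty}\le C(m_j,\alpha)\lambda^{3|\alpha|}$ for every $\alpha$.
\item $|\cZ|+|\pi|\le\lambda^{-1+1/(m_j+1)}$ and $|\nabla\cZ|\le\lambda^{1/(m_j+1)}$.
\item $\cZ$ is the sum of an oscillatory part and a remainder. The first is supported in $|x|\le\lambda_{j-1}^{-1}$ and vanishes for $t\le t_0$ if $t_0>t_-$. The second is at most $\lambda^{-1}$ in $H^{m_j}\cap C^{m_j}$, in space and time.
\item $|\nabla w(t,0)-\widetilde\chi\,\ba\otimes k|\le\lambda^{-1/2}$, and
\[
 |\nabla w|\le2\sigma^{5/4}\mathbf 1_{\{|x|\le1/\lambda_{j-1}\}}+\lambda^{-1/2},\qquad
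 -CW\sigma^{5/4}\Id\le D^2\pi\le\sigma^{-1}\Id .
\]
\item The flow of $u+w$ between any two times of $I'$ has gradient at most $\sigma^2/3$.
\end{enumerate}
\end{proposition}

The rest of this section is the proof.

\subsection{The leading wave and the transverse equation}
Let $y=X_{t,t_0}(x)$ be the label at time $t_0$, and let $J=\nabla X_{t_0,t}(y)$. The phase $\phi=k(t_0)\cdot y$ is transported, and $\kappa=\nabla\phi=J^{-T}k(t_0)$ equals $k$ at the origin. We use \emph{profiles} $f(t,x,\theta)$, of period one in $\theta$, and evaluate them at $\theta=\lambda\phi$. Then $D_t$ acts at fixed $\theta$, and $\nabla$ becomes $\nabla+\lambda\kappa\partial_\theta$. We write $\langle f\rangle$ for the average in $\theta$, and $\partial_\theta^{-1}$ for the primitive with zero average.

A profile is \emph{oscillatory} if it has zero average and is supported in the tube
\[
 \{t\ge t_0,\ |y|\le2/\Lambda\}\subset\{|x|\le\lambda_{j-1}^{-1}\}.
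\]
For such a profile we put
\[
 |f|_m=\sum_{|\alpha|+n\le m}\Lambda^{-|\alpha|-n}\sup\frac{|\partial^\alpha\partial_\theta^nf|}{\Gamma(t)} .
\]

\begin{lemma}\label{lem:trans}
For every oscillatory $f$ there are oscillatory $V$ and $P$ such that
\begin{equation}\label{eq:trans}
 D_tV+V\cdot\nabla u+\kappa\partial_\theta P=f,\qquad \kappa\cdot V=0,\qquad V|_{t=t_0}=0 .
\end{equation}
They satisfy $|V|_m+|P|_m\le\Lambda|f|_m$.
\end{lemma}
\begin{proof}
Let $A$ be the product of $J$ with a fixed isometry from $\R^2$ onto $k(t_0)^\perp$, and let $A^\dagger=(A^TA)^{-1}A^T$. The range of $A$ is $\kappa^\perp$, and $D_tA=(\nabla u)A$. With $V=A\mathsf v$, equation \eqref{eq:trans} is equivalent to
\begin{equation}\label{eq:coord}
 D_t\mathsf v+2A^\dagger(\nabla u)A\,\mathsf v=A^\dagger f,\qquad
 |\kappa|^2\partial_\theta P=\kappa\cdot f-2\kappa\cdot(\nabla u)V .
\end{equation}
The first equation is an ordinary differential equation at each $(y,\theta)$. By (W1) and (P2), its propagator at $y=0$ is at most $D^2\Gamma(t)/\Gamma(s)$. On the tube its coefficient differs from the one at $y=0$ by at most $D^C/\Lambda$. Gronwall's inequality for $\mathsf v/\Gamma$ gives the same bound there, up to a factor of two.

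A scaled label derivative of the coefficient is at most $\Lambda^{-1/2}$. So differentiation in $(y,\theta)$ and induction on the order bound all these derivatives of $\mathsf v/\Gamma$ by $C_*D^C|f|_m$. Time derivatives and $P$ are read off from \eqref{eq:coord}.
\end{proof}

Extend $\ba$ to the tube as the solution of the homogeneous equation \eqref{eq:coord} that equals $\ba(t_0)$ at time $t_0$. The same comparison gives $|\ba(t,x)-\ba(t)|\le D^C\Lambda^{-1}|\ba(t)|$. By (W2), on the tube we therefore have
\begin{equation}\label{eq:sign}
 |\ba||\kappa|\le2\sigma^{5/4},\qquad
 0<p_{\rm w}|\kappa|^2\le CW\sigma^{5/4},\qquad\text{where}\quad
 p_{\rm w}=\frac{2\kappa\cdot(\nabla u)\ba}{|\kappa|^2}.
\end{equation}

By \cite[Lemma~3.1]{ABC} there is a smooth odd function $F$ of period one with
\begin{equation}\label{eq:profile}
 F'(0)=1,\qquad -C\sigma^{-3}\le F'\le1,\qquad |F^{(n)}|\le C_n\sigma^{3n}.
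\end{equation}
Its derivative is a normalized bump of width $\sigma^{-3}$ minus its average. Let $e\in[0,1]$ be a fixed radial cutoff in the variable $\Lambda y$, equal to one for $|y|\le1/\Lambda$ and zero for $|y|\ge2/\Lambda$. Put
\[
 V_0=\widetilde\chi\,e\,\ba F(\theta),\qquad P_0=-\widetilde\chi\,e\,p_{\rm w}\,\partial_\theta^{-1}F .
\]
This pair satisfies the first two equations of \eqref{eq:trans} with $f=\widetilde\chi'e\,\ba F$. Moreover $|V_0|_m+|P_0|_m\le\Lambda$.

\subsection{The corrections}
The unknown is $\cU=(V,P,Z,B,\Pi)$. The profiles $V\perp\kappa$, $P$ and $Z$ are oscillatory, and the \emph{mean} $(B,\Pi)$ does not depend on $\theta$. Put $Q=-\partial_\theta^{-1}(\kappa\times V)/|\kappa|^2$, so that $\kappa\times\partial_\theta Q=V$. We set
\begin{equation}\label{eq:ansatz}
 w=\lambda^{-1}V+\lambda^{-2}w_2,\qquad
 w_2=\nabla\times Q+\eps\kappa Z+B,\qquad \pi=\lambda^{-2}(P+\Pi).
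\end{equation}
The part $\lambda^{-1}V+\lambda^{-2}\nabla\times Q$ is the full curl of $\lambda^{-2}Q$. Hence
\begin{equation}\label{eq:divw}
 \eps^{-1}\diver w=\lambda^{-1}|\kappa|^2\partial_\theta Z
 +\lambda^{-2}\bigl(\nabla\cdot(\kappa Z)+\eps^{-1}\diver B\bigr).
\end{equation}
The longitudinal profile $Z$ accounts for the slight compression of the wave. Because it enters \eqref{eq:ansatz} with a factor $\eps$, no negative power of $\eps$ appears below. We use the norm
\[
 [\cU]_m=|V|_m+|P|_m+|Z|_m+\|\cZ(B,\Pi)\|_m .
\]

Insert \eqref{eq:ansatz} into \eqref{eq:expand}, and separate the oscillatory part from the average. Since $\kappa\cdot V=0$,
\[
 w\cdot\nabla w=\lambda^{-2}\bigl(V\cdot\nabla V+(\kappa\cdot w_2)\partial_\theta V\bigr)+O(\lambda^{-3}).
\]
The quadratic terms of the second equation are $O(\lambda^{-3})$. The residual therefore equals $\lambda^{-1}(\widetilde\chi'e\,\ba F,0)$ provided that
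\begin{align}
 D_tV+V\cdot\nabla u+\kappa\partial_\theta P&=\widetilde\chi'e\,\ba F+\lambda^{-1}\cE_1(\cU),\label{eq:s1}\\
 c^2|\kappa|^2\partial_\theta Z+\eps V\cdot\nabla h&=\lambda^{-1}\cE_2(\cU),\label{eq:s2}\\
 \cL(B,\Pi)&=-\lambda^2\cR(u,h)-\bigl(\langle V\cdot\nabla V+(\kappa\cdot w_2)\partial_\theta V\rangle,\,0\bigr)+\lambda^{-1}\cE_3(\cU).\label{eq:s3}
\end{align}
Here the $\cE_i$ collect the remaining terms. They are linear and quadratic expressions in $V,P,Z,Q$ and $\cZ(B,\Pi)$ and their derivatives of order at most two, and their coefficients are bounded by $\Lambda^C$ together with their scaled derivatives. We note three properties.
\begin{itemize}[leftmargin=*]
\item Each term of $\cE_1$ and $\cE_2$ contains an oscillatory factor. It is therefore supported in the tube and carries the weight $\Gamma$.
\item Each term of $\cE_3$ is quadratic or contains the coefficient in \eqref{eq:mismatch}. It is supported in the tube or has a factor in $L^2$ coming from the mean.
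\item The average in \eqref{eq:s3} does not involve $B$, because $\langle\partial_\theta V\rangle=0$.
\end{itemize}
Since $\Gamma\le1$, Sobolev embedding and Leibniz' rule give
\begin{equation}\label{eq:lip}
 \sum_{i=1,2}|\cE_i(\cU)-\cE_i(\cU')|_m+\|\cE_3(\cU)-\cE_3(\cU')\|_m
 \le\Lambda^C\bigl(1+[\cU]_{m+5}+[\cU']_{m+5}\bigr)[\cU-\cU']_{m+5}.
\end{equation}
Also $\cE_i(0)=0$, and $\|\lambda^2\cR\|_m\le1$ by \eqref{eq:res}.

We solve the system by iteration, starting from $\cU_0=0$. Given $\cU_n$, we put it into the terms $\cE_i$ and define $\cU_{n+1}$ in three stages. First, $(V,P)$ is $(V_0,P_0)$ plus the solution of \eqref{eq:trans} with source $\lambda^{-1}\cE_1$. Next, $Z$ is obtained from \eqref{eq:s2} with this $V$. Last, $(B,\Pi)$ is obtained from \eqref{eq:s3} with these $V$ and $Z$, by Theorem~\ref{thm:inverse}. There we take $\chi=1$ from the midpoint of $[t_-,t_-']$ onward. The iteration respects the reflection $(x,\theta)\mapsto(-x,-\theta)$. If $t_0>t_-$, it also preserves the vanishing of the oscillatory profiles for $t\le t_0$.

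By Lemma~\ref{lem:trans}, \eqref{eq:inverse} and \eqref{eq:lip}, we have $[\cU_1]_m\le\Lambda^C$. As long as the iterates obey twice this bound,
\[
 [\cU_{n+1}-\cU_n]_m\le\Lambda^C\lambda^{-1}[\cU_n-\cU_{n-1}]_{m+10}.
\]
The exponent $C$ depends neither on $m$ nor on $n$, because all constants that do are at most $D$. By \eqref{eq:K} and induction,
\begin{equation}\label{eq:iter}
 [\cU_n]_m\le\Lambda^C,\qquad [\cU_n-\cU_1]_m\le\Lambda^C\lambda^{-1},\qquad
 [\cU_{n+1}-\cU_n]_m\le\Lambda^C\lambda^{-n/2}.
\end{equation}
We stop at $n=40K_{j+1}$. Only a number of derivatives bounded in terms of $m_j$ has been used. Equations \eqref{eq:s1}--\eqref{eq:s3} then hold, when $\chi=1$, up to the errors $\lambda^{-1}(\cE_i(\cU_n)-\cE_i(\cU_{n-1}))$. By \eqref{eq:iter} and (W3), the residual of $(u+w,h+\pi)$ is at most $\lambda_{j+1}^{-15}$ in $L^2$ at those times.

\subsection{Smoothing and conclusion}
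A derivative of an evaluated profile costs at most $\lambda^2$. Convolve $(w,\pi)$ at scale $\lambda^{-3}$ with a smooth compactly supported kernel. We take the kernel even in $x$, using only past times, with integral one and with vanishing moments of orders $1,\dots,40K_{j+1}$. This operation commutes with $\cZ$ and gives (b). By Taylor's formula, it changes $\cZ$ by at most $\lambda_{j+1}^{-20}$ in $H^{m_j+3}\cap C^{m_j+3}$ on $I'$. The expression \eqref{eq:expand} depends only on $\cZ$ and its first derivatives, so (a) follows.

Statement (c) follows from \eqref{eq:ansatz}, \eqref{eq:divw}, \eqref{eq:iter} and \eqref{eq:K}. For the mean $\Pi$ itself we use $\|\Pi(t)\|_{L^\infty}\le C\|\nabla\Pi(t)\|_{H^1}$. In (d), the remainder is the sum of the mean and the smoothing error. The mean is at most $\lambda^{-2}\Lambda^{C+m_j}$ in $H^{m_j}\cap C^{m_j}$, so (d) follows from \eqref{eq:K}.

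By the second bound of \eqref{eq:iter},
\begin{equation}\label{eq:leading}
 \nabla w=\widetilde\chi\,eF'\,\ba\otimes\kappa+O(\lambda^{-1/2}),\qquad
 D^2\pi=-\widetilde\chi\,e\,p_{\rm w}F'\,\kappa\otimes\kappa+O(\lambda^{-1/2}),
\end{equation}
where the implied constants may be taken equal to one. At the origin $\theta=0$ and $eF'=1$. By \eqref{eq:sign} and \eqref{eq:profile}, the leading term of $D^2\pi$ is at most $CW\sigma^{5/4-3}\Id$. This proves (e).

For (f), consider a trajectory of $u+w$. Write the gradient of the new flow along it as $JY$, where $J$ is the deformation of the parent, regarded as a function of $(t,x)$. We have $|w\cdot\nabla J|\le\lambda^{-1/2}$ and $J^T\kappa=k(t_0)$. Thus \eqref{eq:leading} gives
\[
 Y'=\bigl(\mathsf b(t)\otimes k(t_0)+O(\lambda^{-1/3})\bigr)Y,\qquad
 \mathsf b\cdot k(t_0)=0,\qquad |\mathsf b|\le2W^2\sigma^{5/4}.
\]
Products of the matrices $\mathsf b\otimes k(t_0)$ vanish. Without the error term, the propagator between two times is therefore $\Id+(\int\mathsf b)\otimes k(t_0)$. By \eqref{eq:scales} and variation of constants, the error term changes its norm by at most a factor of two. The gradient of the new flow is thus at most $CW^4\sigma^{5/4}$. Since $W=\sigma^{1/10}$, this is less than $\sigma^2/3$. Proposition~\ref{prop:step} is proved.

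\section{A sequence of approximate solutions}\label{sec:sequence}

\subsection{The initial flow}
Fix odd divergence-free fields $U^1,U^2\in C_c^\infty(\R^3)$ with $\nabla U^1(0)=e_1\otimes e_2$ and $\nabla U^2(0)=e_3\otimes e_2$. Let $u^0$ and $h^0$ be the velocity and the pressure of the \emph{incompressible} Euler flow with datum $U^1+\zeta_1U^2$. This flow exists on a fixed interval about $t=0$. All its derivatives are bounded in $L^2\cap L^\infty$, uniformly in $\zeta_1\le1$. Choose $C_0\ge10$ so that it satisfies (P1) with $C_0/2$. Its residual is
\[
 \cR(u^0,h^0)=(0,\eps D_th^0),
\]
which is at most $\lambda_1^{-10}$ in $L^2$ for $\eps\le\eps_0$. For large $N$, the pair $(u^0,h^0)$ is therefore a parent for step $1$ on $[-\tau_1,\tau_1]$.

\subsection{The induction}
Write $M_j(t)=\nabla u^j(t,0)$.

\begin{theorem}\label{thm:sequence}
For large $N$ and every $0<\eps\le\eps_0$, there are times $0=t_1=t_2<t_3<\cdots$ and pairs $(u^j,h^j)$ on $I_j\times\R^3$, where
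\[
 I_j=[-2^{-j}\tau_1,S_j],\qquad S_j=t_j+\tau_j,
\]
with the following properties for $j\ge1$.
\begin{enumerate}[label=\textup{(T\arabic*)},leftmargin=*]
\item The pair $(u^j,h^j)$ is obtained from $(u^{j-1},h^{j-1})$ by Proposition~\ref{prop:step}, with a wave $(k_j,\ba_j)$ over $M_{j-1}$. For $j\ge2$ this wave starts at $t_0=t_j$.
\item The pair $(u^j,h^j)$ satisfies \textup{(P1)--(P4)} for step $j+1$.
\item $t_{j+1}-t_j\le\tau_j/2$, and on $[t_{j+1},S_j]$,
\[
 |M_j-M_{j-1}-\ba_j\otimes k_j|\le\lambda_j^{-1/2}.
\]
\item At time $t_{j+1}$ the wave has strength $\sigma_j$, and its couplings satisfy $\eta_j/\nu_j=\zeta_j$ and $1/2\le\nu_j\le2$.
\end{enumerate}
\end{theorem}
\begin{proof}
By (T3) at the preceding step and \eqref{eq:scales}, $S_j<S_{j-1}$. So step $j$ can be carried out on $I=[-2^{1-j}\tau_1,S_j]$ with $I'=I_j$. We have $|I|\le2\tau_1\le T_0$ and $2^{-j}\tau_1\ge D^{-1}$.

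\emph{1. The first wave.} Take the wave over $M_0$ on all of $I$ whose frame at time zero is $(e_1,e_2,e_3)$. Normalize $k$ at the left end of $I$, and normalize $\ba$ so that the strength at time zero is $\sigma_1$. Its couplings at time zero are $\nu_1=1$ and $\eta_1=\zeta_1$. Since $M_0$ and $M_0'$ are bounded and $\tau_1$ is small, (W1) and (W2) hold. We take $\widetilde\chi\equiv1$. This gives (T1), (T3) and (T4) for $j=1$.

\emph{2. A later wave.} Let $j\ge2$. By (T3), on $[t_j,S_j]$ the matrix $M_{j-1}$ has the form \eqref{eq:split}, with $B=M_{j-2}$ and $|E|\le\lambda_{j-1}^{-1/2}$. By (T4), the preceding wave has strength $\sigma_{j-1}$ and ratio $\zeta=\zeta_{j-1}=L_j^{-2}$ at time $t_j$. Thus $r$ is comparable to $\sigma_{j-1}^{1/2}$, and $T=r\tau_j$ is comparable to $L_{j+1}^3$.

By (P1), $|\tr B|\le C_0$. By (P2), $|B|\le W_{j-2}=\sigma_{j-1}^{1/10}$. Since the origin is fixed, $B'$ is the value of $D_t\nabla u^{j-2}$ there, so $|B'|\le CW_{j-2}^2$. The couplings of the preceding wave therefore have derivatives at most $CW_{j-2}^2$. With \eqref{eq:scales} we obtain
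\[
 \delta+\tau_j\le C\bigl(\tau_j\zeta^{-1}W_{j-2}^2+W_{j-2}\,\sigma_{j-1}^{-1/2}+\lambda_{j-1}^{-1/2}\bigr)
 \le\sigma_{j-1}^{-1/4}.
\]
Take $\zeta_+=\zeta_j=K_{j+1}^{-4}\zeta$. Then $(\zeta\zeta_+)^{-1/2}=L_jL_{j+1}$, and the hypotheses of Lemma~\ref{lem:trace} hold for large $N$ by \eqref{eq:scales}.

Let $t_{j+1}$ be the time given by (e) of Proposition~\ref{prop:ABC}. It satisfies
\begin{equation}\label{eq:gap}
 L_j^2/r\le t_{j+1}-t_j\le4L_jL_{j+1}/r\le\tau_j/2 .
\end{equation}
Multiply the amplitude of the new wave by a constant, so that its strength at $t_{j+1}$ is $\sigma_j$. By (a) and (e), its strength on $[t_j,S_j]$ is at most $CT^2\sigma_j\le\sigma_j^{5/4}$. Statements (b) and (c) give (W1) and the rest of (W2).

Let $\widetilde\chi$ rise from zero to one on $[t_j,t_j+1/(2r)]$. By (d) and \eqref{eq:scales}, $\Gamma\le Ce^{-L_j}\le\lambda_{j+1}^{-20}$ on this interval. So (W3) holds. Proposition~\ref{prop:step} now gives (T1), and (T3) follows from its part (e), since $\widetilde\chi=1$ after $t_{j+1}$. Finally $|\nu_j/\nu_{j-1}-1|\le2\zeta_{j-1}$ and $\nu_1=1$. The sum of the $\zeta_i$ is small, so (T4) holds.

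\emph{3. The new parent.} Here (a)--(f) refer to Proposition~\ref{prop:step}. Statement (a) is (P4). Summing (b) over the steps $i\le j$, and using $C_*\le\lambda_j$, gives (P3) with $D=\lambda_j^4$. Statements (e) and (f) give (P2), since $W_{j-1}\sigma_j^{5/4}$ is much smaller than $\sigma_j^2$.

For (P1), statement (c) bounds the changes of $u$, $h$, $\nabla h$ and $\eps^{-1}\diver u$ at step $i$ by $C\lambda_i^{-1/2}$. By (e), the upper bound for $D^2h$ increases by at most $\sigma_i^{-1}$. Since $\sigma_i^{5/4}\le\lambda_{i-1}^{1/32}$, statement (e) also gives
\[
 |\nabla u^i-\nabla u^{i-1}|\le3\lambda_{i-1}^{-1/32}\,\ww^{1/2}.
\]
For large $N$ the sums of these errors over $i$ are less than one. This proves (T2).
\end{proof}

By \eqref{eq:gap} and \eqref{eq:scales}, the times $t_j$ increase to a limit $T_\infty$, and $T_\infty<S_j$ for every $j$. Moreover
\begin{equation}\label{eq:T}
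 T_1:=L_2^2/(2\sigma_1^{1/2})\le t_3<T_\infty<\tau_1=:T_2 .
\end{equation}
The numbers $T_1$ and $T_2$ do not depend on $\eps$.

\section{The limit and its singularity}\label{sec:limit}

\subsection{Convergence}
Fix $T<T_\infty$ and an order $m$. For large $j$ we have $t_j>T$ and $m_j\ge m$. By Proposition~\ref{prop:step}(d), the increment of step $j$ is then at most $\lambda_j^{-1}$ in $H^m\cap C^m$ on $[0,T]\times\R^3$. So $(u^j,h^j)$ converges in all these norms to a smooth pair $(u,h)$ on $[0,T_\infty)\times\R^3$. By (P4), $\cR(u,h)=0$.

At $t=0$, the initial flow and each of the finitely many increments with $m_j\le m$ are bounded in $H^m$ independently of $\eps$, by Proposition~\ref{prop:step}(b). The other increments are summable. Hence
\begin{equation}\label{eq:data}
 \|u(0)\|_{H^m}+\|\eps h(0)\|_{H^m}\le C_m .
\end{equation}

By Proposition~\ref{prop:step}(c) and interpolation, the $C^\beta$ norm of the increment $\cZ$ of step $j$ is at most $C\lambda_j^{\beta-1+1/(m_j+1)}$. This is summable for every $\beta<1$. Thus
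\begin{equation}\label{eq:holder}
 \sup_{t<T_\infty}\bigl(\|u(t)\|_{C^\beta}+\|h(t)\|_{C^{1,\beta}}+\|\eps^{-1}\diver u(t)\|_{C^\beta}\bigr)\le C_\beta .
\end{equation}
Only finitely many oscillatory parts meet the complement of a given neighborhood of the origin. By Proposition~\ref{prop:step}(d), all derivatives of $(u,h)$ are therefore bounded there up to $T_\infty$.

\subsection{The vorticity at the origin}
Let $j\ge2$ and $t_j\le t\le t_{j+1}$. The oscillatory parts of the later steps vanish at this time. By Proposition~\ref{prop:step}(d) and (e),
\[
 \curl u(t,0)=k_{j-1}\times\ba_{j-1}+\widetilde\chi\,k_j\times\ba_j+O(W_{j-2}).
\]
Since $W_{j-2}\tau_j\le1$, the strength of wave $j-1$ stays comparable to $\sigma_{j-1}$ on this interval. The first term is this strength times the vector $E_3$ of the frame of wave $j-1$. The second term is perpendicular to $k_j$. Taking the component along $k_j$ and using Proposition~\ref{prop:ABC}(a), we obtain
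\[
 |\curl u(t,0)|\ge C^{-1}\sigma_{j-1}L_{j+1}^{-6}-C\sigma_{j-1}^{1/10}\ge\sigma_{j-1}^{1/2}.
\]
So $|\curl u(t,0)|\to\infty$ as $t\uparrow T_\infty$. By uniqueness of smooth solutions, $T_\infty$ is the maximal time of existence.

\subsection{Proof of Theorem~\ref{thm:main}}
Return to the original variables. The velocity is $\eps u(\eps t,x)$, and $\rho-1$ is a smooth function of $\eps^2h(\eps t,x)$ that vanishes at zero. The lifespan is $T_*=T_\infty/\eps$, which lies in the stated range by \eqref{eq:T}. The bounds \eqref{eq:data} and \eqref{eq:holder} become \eqref{eq:small} and \eqref{eq:noshock}. This proves the theorem with data $d=(\rho_0-1,u_0)$ in $\bigcap_kH^k$.

It remains to make the support compact. For small $\eps$, all propagation speeds are less than two. Let $\chi_R$ be a rescaled radial cutoff, equal to one on $|x|\le R$ and zero on $|x|\ge2R$. As $R\to\infty$, the data $\chi_R(1-\chi_{R/8})d$ tend to zero in every $H^k$. For large $R$ they therefore have a smooth solution on $[0,T_2/\eps]$ that is within $\eps^3$ of the constant state in $H^4$. By finite speed of propagation, this solution agrees with the one constructed above for $R/4+2t\le|x|\le R-2t$ and $t<T_*$.

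Take also $R>8T_2/\eps$. Use the constructed solution for $|x|\le R/2$ and the second solution for $|x|\ge R/2$. The result is the solution with data $\chi_Rd$, and it has all the stated properties. \qed

\end{document}
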